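\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{$\diamond$}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ep}{\epsilon}
\newcommand{\Ep}{E_\perp}
\newcommand{\ora}{\overrightarrow}

\begin{document}

\title{Moebius rigidity for simply connected Anosov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X,Y$ be complete, simply connected surfaces of bounded geometry, without conjugate points, whose geodesic flows are Anosov. We prove that every Moebius homeomorphism $\partial X\to\partial Y$ is the boundary map of an isometry. The curvature may change sign, and no group action is assumed. For surfaces of bounded geometry, this removes the negative curvature hypothesis from a theorem of Biswas, and the cocompactness hypothesis from the theorem of Guillarmou, Lefeuvre and Paternain. It also gives marked length spectrum rigidity for a class of Anosov surfaces with cusps or of infinite type.
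\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A map between the boundaries at infinity of two spaces is called Moebius if it preserves cross-ratios. The Moebius rigidity problem asks whether such a homeomorphism must come from an isometry. For equivariant maps between universal covers of closed negatively curved manifolds, this is the marked length spectrum problem of Burns and Katok (see \cite{otal1}, \cite{biswas3}).

For closed surfaces the problem was solved in negative curvature by Otal \cite{otal2} and Croke \cite{croke}. Guillarmou, Lefeuvre and Paternain \cite{glp} solved it for all closed oriented surfaces with Anosov geodesic flow. Less is known without a group action. Bourdon \cite{bourdon} treated rank one symmetric spaces. Biswas \cite{biswas3}, \cite{biswas5} extended Moebius homeomorphisms between boundaries of proper, geodesically complete CAT($-1$) spaces to $(1,\log 2)$-quasi-isometries, called circumcenter maps. The main theorem of \cite{biswas8} states that the circumcenter map is an isometry for surfaces with $-b^2\le K\le -1$. Incerti-Medici \cite{im} constructed circumcenter maps for a class of Hadamard manifolds, and gave a sufficient condition for them to be isometries in dimension two. Lefeuvre \cite{lef} proved a related rigidity theorem for negatively curved, asymptotically hyperbolic surfaces. All these results without a group action need a sign condition on the curvature.

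We replace the sign condition by uniform hyperbolicity of the geodesic flow. Let $M$ be a complete surface without conjugate points. For $v\in T^1M$, put $r_T^\pm(v)=j'(0)$, where $j''+Kj=0$ along the geodesic of $v$, $j(0)=1$ and $j(\mp T)=0$. The limits $r^\pm=\lim_{T\to\infty}r^\pm_T$ are the slopes of the unstable and stable Green bundles (see \cite{eberlein}).

\begin{definition}
An Anosov plane is a complete, simply connected Riemannian surface without conjugate points such that $K$ and each of its covariant derivatives is bounded, and $\inf(r^+-r^-)>0$.
\end{definition}

The last condition is the usual criterion for the geodesic flow to be Anosov. It holds when $K\le-1$, since then $r^+\ge1$ and $r^-\le-1$. The universal cover of a closed Anosov surface is an Anosov plane \cite{eberlein}, \cite{kling}, and it may have positive curvature and focal points \cite{gulliver}. An Anosov plane is Gromov hyperbolic, and its boundary carries a cross-ratio given by the usual formula (section 2.2).

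\begin{theorem}\label{mainthm}
Let $X,Y$ be Anosov planes. Then every Moebius homeomorphism $f:\partial X\to\partial Y$ extends to a unique isometry $F:X\to Y$.
\end{theorem}

\begin{cor}\label{mls}
Consider two bi-Lipschitz equivalent Riemannian metrics on a connected surface $\Sigma$ whose universal covers are Anosov planes. Suppose that the limit set of $\pi_1(\Sigma)$ is the whole circle at infinity. If the metrics have the same marked length spectrum, then they are isometric by a map homotopic to the identity.
\end{cor}

For closed $\Sigma$ this is a new proof of the theorem of \cite{glp}. The corollary also applies to finite area surfaces with cusps, and to surfaces of infinite type and infinite area with full limit set.

Theorem \ref{mainthm} has two limitations. It says nothing in higher dimensions, where the analogous statement would contain the Burns--Katok conjecture. It also assumes bounds on the derivatives of $K$, which we have not been able to remove. These are automatic in the cocompact case, but they do not appear in \cite{biswas8}, so the statement made there is recovered only for surfaces of bounded geometry. On the other hand, the argument of \cite{biswas8} rests on an assertion, quoted from the preprint \cite{biswas6}, that a single measure is balanced both at a point and at its image under the circumcenter map. We have not been able to verify that assertion, and the later paper \cite{im} obtains for pinched surfaces a $(1,\log\frac43)$-quasi-isometry. Our proof does not use circumcenter maps.

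We work instead with flow-invariant functions on the unit tangent bundle which are holomorphic on each fibre. The idea that a conjugacy of geodesic flows preserves such functions is due to Pestov and Uhlmann \cite{pu} for simple discs, and to \cite{glp} for closed surfaces. Our use of exponentials and products follows \cite{su} and \cite{blp}. The proof in \cite{glp} ends with the Torelli theorem and Katok's theorem on conformal metrics, both of which need compactness. Two steps here are different. We transfer holomorphicity by showing that the fibrewise Hilbert transform has limits at infinity which depend only on the cross-ratio. We then construct, for each $y\in Y$, a bounded holomorphic invariant function which vanishes exactly on the geodesics through $y$. Counting its zeros on a fibre of $T^1X$ shows that $f$ sends concurrent geodesics to concurrent geodesics.

Section 2 contains the facts we need about a single Anosov plane. Theorem \ref{mainthm} and Corollary \ref{mls} are proved in section 3.

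\section{Preliminaries}

Let $M$ be an oriented Anosov plane with a base point $o$, let $\pi:T^1M\to M$ be the projection, and let $g_t$ be the geodesic flow. All geodesics of $M$ are minimizing. We write $\ora{xx'}$ for the unit vector at $x$ pointing to $x'$.

\subsection{Jacobi fields}

Let $E$ generate $g_t$, let $V$ generate the rotations $R_\theta$ of the fibres, and let $\Ep=[V,E]$. Then $[V,\Ep]=-E$ and $[E,\Ep]=KV$. The three fields preserve the Liouville measure $dA\,d\theta/2\pi$, and are orthonormal for the Sasaki metric. If $j''+Kj=0$, then $dg_t$ sends $j(0)\Ep+j'(0)V$ to $j(t)\Ep+j'(t)V$.

The functions $r^\pm$ are bounded and solve $Er+r^2+K=0$. Put $w=r^+-r^-$ and $a=\frac12\inf w$. Along a geodesic $\gamma$, put $\tau(s,t)=\frac12\int_s^tw$. Write the metric in polar coordinates about $x$ as $dt^2+J(x,\cdot)^2d\theta^2$. Since $Ew=-(r^++r^-)w$, we have for $s\le t$
\begin{equation}\label{jacobi}
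\exp\int_s^tr^\pm=\sqrt{\frac{w(s)}{w(t)}}\,e^{\pm\tau(s,t)},\qquad
J(\gamma(s),\gamma(t))=\frac{2\sinh\tau(s,t)}{\sqrt{w(s)w(t)}}.
\end{equation}
In particular $r_T^\pm\to r^\pm$ uniformly, and along every ray from $x$
\begin{equation}\label{growth}
J(t+s)\ge c\,e^{as}J(t)\qquad(s,t\ge0).
\end{equation}
Thus $\int_0^tJ\le CJ(t)$, and integration by parts along rays gives the Poincar\'e inequality
\begin{equation}\label{poincare}
\|h\|_{L^2}\le C\|\nabla h\|_{L^2},\qquad h\in C_c^\infty(M).
\end{equation}
The next lemma is a classical computation of E. Hopf.

\begin{lemma}\label{hopf}
The functions $r^\pm$ are $C^1$, with bounded derivative.
\end{lemma}

\begin{proof}
Let $j_T$ be the Jacobi field defining $r_T^+(v)$. For a unit vector $\zeta$ tangent to $T^1M$ at $v$, differentiating the Jacobi equation gives
$$\zeta r_T^+=-\int_{-T}^0\zeta(K\circ\pi\circ g_t)\,j_T(t)^2\,dt.$$
By \eqref{jacobi}, the first factor is $O(e^{\tau(t,0)})$ and $j_T(t)=O(e^{-\tau(t,0)})$. So these derivatives are bounded and converge uniformly as $T\to\infty$. Finally $r^-(v)=-r^+(-v)$.
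\end{proof}

Let $h^\pm_s$ be the flows of the $C^1$ fields $U^\pm=\Ep+r^\pm V$. We have $[E,U^\pm]=-r^\pm U^\pm$ and $dg_t\,U^\pm=\exp(\int_0^tr^\pm)\,U^\pm$.

\begin{lemma}\label{distance}
On the set $\{d(x,x')\ge1\}$, every covariant derivative of positive order of $d(x,x')$ and of $\log J(x,x')$ is bounded.
\end{lemma}

\begin{proof}
We show that the derivatives of $d$ are bounded, and that those involving both variables are $O(1/J)$. This suffices, because $|\nabla_x\nabla_{x'}d|=1/J$.

Take Fermi coordinates $A(t,n)^2dt^2+dn^2$ with $x=(0,0)$ and $x'=(T,0)$. Nearby geodesics are graphs solving $n''=\Psi(t,n,n')$. Here $\Psi(t,0,0)=0$, the linear part of $\Psi$ is $-Kn$, and all derivatives of $A$ and $\Psi$ along $n=n'=0$ are uniformly bounded. Consider the solution with $n(0)=p$ and $n(T)=q$, and let $n_{jk}=\partial_p^j\partial_q^kn$ at $p=q=0$. Put $e_0(t)=e^{-\tau(0,t)}$ and $e_1(t)=e^{-\tau(t,T)}$. The product $e_0e_1$ is constant and comparable to $1/J(x,x')$. We claim that
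$$|n_{jk}|+|n'_{jk}|\le C_{jk}\,e_0^{\min(j,1)}e_1^{\min(k,1)}.$$

For $j+k=1$ this follows from \eqref{jacobi}. For $j+k\ge2$, the function $n_{jk}$ vanishes at $0$ and $T$, and $n_{jk}''+Kn_{jk}$ is a sum of products of at least two terms of lower order, with bounded coefficients. By induction this sum is $O(e_0^2)$ if $k=0$, is $O(e_1^2)$ if $j=0$, and is $O(e_0e_1)$ otherwise. By \eqref{jacobi}, the Dirichlet Green function of the Jacobi operator and its first derivatives are $O(e^{-|\tau(s,t)|})$. Integration proves the claim.

By the first variation formula, $\partial_qd=n'/\sqrt{A^2+n'^2}$ at $t=T$, and similarly for $-\partial_pd$ at $t=0$. This gives the required bounds for derivatives in $p$ and $q$. The eikonal equation $\partial_Td=A\sqrt{1-(\partial_qd)^2}$, and its analogue at $x$, replace a tangential derivative by a normal one at the same endpoint. Induction on the number of tangential derivatives completes the proof.
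\end{proof}

\subsection{The boundary and the cross-ratio}

By \eqref{growth}, geodesics issuing from a point diverge at a uniform exponential rate. Hence $M$ is Gromov hyperbolic \cite[III.H.1.26]{bh}. Moving the endpoints of a segment and applying \eqref{jacobi} to the resulting Jacobi fields gives the following.

\medskip
\noindent(S) \emph{If corresponding endpoints of two geodesic segments are within distance $D$, then a unit tangent vector of the first, at distance at least $R$ from its ends, is within $C_De^{-aR}$ of a unit tangent vector of the second.}
\medskip

As in negative curvature, hyperbolicity and (S) imply that two points of $M\cup\partial M$ are joined by a unique geodesic, which depends continuously on them. Thus $M\cup\partial M$ is a closed disc. The Busemann functions
$$B_\xi(x)=\lim_{z\to\xi}\,(d(x,z)-d(o,z))$$
exist and have gradient $-\ora{x\xi}$. If $z\to\xi$ and $z'\to\eta\ne\xi$, then the Gromov product $(z|z')_x$ tends to $0$ for $x$ on the geodesic $(\xi,\eta)$. Changing the base point, we see that it has a limit $(\xi|\eta)_x\ge0$ for every $x$, which is continuous and satisfies
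\begin{equation}\label{basepoint}
B_\xi(x)+B_\eta(x)=2(\xi|\eta)_x-2(\xi|\eta)_o.
\end{equation}
With $\rho_x(\xi,\eta)=e^{-(\xi|\eta)_x}$, the cross-ratio of four distinct points is
$$[\xi,\xi',\eta,\eta']=\frac{\rho_x(\xi,\eta)\rho_x(\xi',\eta')}{\rho_x(\xi,\eta')\rho_x(\xi',\eta)}.$$
It does not depend on $x$. Since $g_t$ contracts $U^-$, the orbits of $h^-$ are the stable leaves $\{\ora{x\xi}:B_\xi(x)=\text{const}\}$. The orbits of $h^+$, the unstable leaves, are their images under the flip $v\mapsto-v$.

The space $\GG$ of oriented geodesics is a smooth surface. It has a measure $\lambda$ for which the Liouville measure is $d\lambda\,dt$. We identify functions on $\GG$ with flow-invariant functions on $T^1M$, and call them even or odd according to their behaviour under the flip. Let $A_R=\{v\in T^1M:R\le d(o,\pi v)\le R+1\}$. By hyperbolicity, $d(o,\gamma(t))=d(o,\gamma)+|t-t_0|+O(1)$, where $\gamma(t_0)$ is a point of $\gamma$ nearest to $o$. So geodesics spend a uniformly bounded time in $A_R$. Those which come within distance $R$ of $o$ spend time at least $2$ there. Therefore
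\begin{equation}\label{annuli}
\|W\|_{L^2(A_R)}\le C\|W\|_{L^2(\GG)},\qquad
\|W\|_{L^2(\GG)}\le\liminf_{R\to\infty}\|W\|_{L^2(A_R)}.
\end{equation}

\subsection{The Hilbert transform and the X-ray transform}

A function on $T^1M$ has a fibrewise Fourier expansion $W=\sum W_k$, with $VW_k=ikW_k$. The fibre average $W_0$ is a function on $M$. We call $W$ \emph{holomorphic} if $W_k=0$ for $k<0$. The fibrewise Hilbert transform is
$$\HH W(v)=-i\sum_k\operatorname{sgn}(k)W_k(v)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^{\pi}W(R_{-\theta}v)\cot\frac\theta2\,d\theta.$$
The operators $E\mp i\Ep$ shift the Fourier index by $\pm1$. This gives the commutator formula of \cite{pu}, valid for distributions:
\begin{equation}\label{commutator}
E\HH W-\HH EW=\Ep W_0+(\Ep W)_0.
\end{equation}
The first term on the right vanishes for odd $W$, and the second for even $W$.

For a function $\Phi$ on $T^1M$ or on $M$, let $I\Phi=\int_{\mathbb R}\Phi\circ g_t\,dt$, a function on $\GG$. For $h$ on $M$ we have $\int_\GG Ih\cdot W\,d\lambda=\int_MhW_0\,dA$. The normal operators of $I$ and of $I\Ep$ are therefore
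$$Nh=(Ih)_0,\qquad N^\perp h=-(\Ep I\Ep h)_0.$$
The kernel of $N$ is $1/(\pi J)$. Also $N^\perp=d^*N'd$, where the kernel of $N'$ is $1/(\pi J)$ times the tensor product of the unit normals to the segment $[x,x']$ at its two ends.

\begin{lemma}\label{schur}
(i) For small $\ep\ge0$, the kernel $e^{\ep d}/J$ defines a bounded operator on $L^2(M)$. In particular $I:L^2(M)\to L^2(\GG)$ and its adjoint $W\mapsto W_0$ are bounded.

(ii) If $S\in C^1_c(\GG)$ is odd, then $(\Ep S)_0=O(1/J(o,\cdot))$ at infinity. In particular $(\Ep S)_0\in L^2(M)$.
\end{lemma}

\begin{proof}
(i) The operator is $2\pi\int_0^\infty e^{\ep t}\mathcal M_t\,dt$, where $\mathcal M_th=(h\circ\pi\circ g_t)_0$ is symmetric and preserves positivity. Fix $\xi\in\partial M$. For $v\in T^1_xM$ and $z=\pi g_tv$ we have $B_\xi(z)-B_\xi(x)=t-2(z|\xi)_x$. By hyperbolicity and \eqref{growth}, the vectors $v$ with $(z|\xi)_x\ge t/4$ lie in an angle $O(e^{-at/4})$. Hence $\varphi=e^{-aB_\xi/6}$ satisfies
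$$\mathcal M_t\varphi\le\big(e^{-at/12}+Ce^{at/6-at/4}\big)\varphi.$$
Schur's test gives $\|\mathcal M_t\|\le Ce^{-at/12}$.

(ii) Write $S=I\tilde S$ with $\tilde S=\chi S/I\chi\in C_c^1(T^1M)$, where $\chi\in C_c^\infty(M)$ and $I\chi>0$ on the support of $S$. Then $(\Ep S)_0$ is the divergence of the vector field
$$\int_{T^1_xM}S(v)\,R_{\pi/2}v\,\frac{d\theta}{2\pi}=\frac1\pi\int_M\tilde S(-\ora{x'x})\,R_{\pi/2}\ora{xx'}\,\frac{dA(x')}{J(x,x')}.$$
Now apply Lemma \ref{distance}. Square integrability follows from $dA=J\,dt\,d\theta$ and \eqref{growth}.
\end{proof}

Let $H^s$ denote the $L^2$ Sobolev spaces of $M$. Let $\varrho$ be a smooth function equal to $d(o,\cdot)$ outside the unit ball about $o$.

\begin{prop}\label{invert}
The maps $N:H^3\to H^4$ and $N^\perp:H^3\to H^2$ are isomorphisms. So is $N:e^{-\ep\varrho}H^3\to e^{-\ep\varrho}H^4$ for small $\ep>0$.
\end{prop}

\begin{proof}
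\emph{Step 1: a Pestov identity.} Let $h\in C_c^\infty(M)$ be real, and let $\Phi$ be $h$ or $\Ep h$. Norms without subscript are $L^2$ norms. We show that
\begin{equation}\label{lower}
\|h\|^2\le C\|h\|_{H^3}\|I\Phi\|_{L^2(\GG)}.
\end{equation}
The smooth functions $u=\int_{-\infty}^0\Phi\circ g_t\,dt$ and $\tilde u=-\int_0^\infty\Phi\circ g_t\,dt$ satisfy $Eu=E\tilde u=\Phi$ and $u-\tilde u=I\Phi$. Put $p=U^+u$ and $q=U^-\tilde u$. Then $(E+r^+)p=U^+\Phi$ and $(E+r^-)q=U^-\Phi$. The flow contracts $U^+$ exponentially in the past and $U^-$ in the future, so $p,q\in L^2(T^1M)$. Define $\mu,\nu$ by $p=\nu+r^+\mu$ and $q=\nu+r^-\mu$. The Riccati equation gives
$$E\mu+\nu=V\Phi,\qquad E\nu-K\mu=\Ep\Phi.$$
So $\mu,\nu,E\mu,E\nu$ are in $L^2$, and we may integrate by parts along $E$. With $Q=\int\big((E\mu)^2-K\mu^2\big)$, we get
$$\int\frac{p\,U^-\Phi-q\,U^+\Phi}{w}=\int(\mu\,\Ep\Phi-\nu\,V\Phi)=Q-\|V\Phi\|^2.$$
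If $q$ is replaced by $U^-u=q+U^-I\Phi$, the left side becomes
$$\int(Vu\,\Ep\Phi-\Ep u\,V\Phi)=\int u\,E\Phi=-\|\Phi\|^2.$$
Subtracting, we obtain
\begin{equation}\label{pestov}
Q+\|\Phi\|^2-\|V\Phi\|^2=\int w^{-1}U^+\Phi\;U^-I\Phi=\int_\GG IG\cdot I\Phi\,d\lambda,
\end{equation}
where $G=(U^-)^*(w^{-1}U^+\Phi)$. By Lemma \ref{hopf}, $|G|\le C\sum_{j\le3}|\nabla^jh|$. By Lemma \ref{schur}(i), the right side of \eqref{pestov} is then at most $C\|h\|_{H^3}\|I\Phi\|_{L^2(\GG)}$.

The Riccati equation gives $Q=\|E\mu-r^\pm\mu\|^2$ for both signs, so $\|\mu\|^2+\|E\mu\|^2\le CQ$. If $\Phi=h$, then $V\Phi=0$ and \eqref{lower} follows. If $\Phi=\Ep h$, then $V\Phi=-Eh$ has the same norm as $\Phi$, and
$$E^2\mu+K\mu=-(E^2+\Ep^2)h=-\Delta h.$$
Pairing with $h$ gives $\|\nabla h\|^2\le CQ^{1/2}\|h\|_{H^1}$. By \eqref{poincare}, $\|h\|^2\le CQ$, and \eqref{lower} follows again.

\emph{Step 2: ellipticity.} We use the uniform pseudodifferential calculus on manifolds of bounded geometry \cite{shubin}. Its operators of order $m$ have kernels supported at bounded distance from the diagonal, and symbols in normal coordinates which are uniformly bounded in $S^m$. They map $H^s$ to $H^{s-m}$, and the uniformly elliptic ones have parametrices in the calculus.

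Let $L$ be $N$ or $N^\perp$, and let $m$ be $-1$ or $1$ respectively. Split the kernel by a cutoff in $d(x,x')$. The part near the diagonal belongs to the calculus, and has principal symbol $2|\zeta|^m$, as in the Euclidean plane (cf.\ \cite{pu}). By Lemma \ref{distance}, every derivative of the remaining kernel is $O(1/J)$. By Lemma \ref{schur}(i), this second part maps $H^s$ to $H^{s'}$ for all $s,s'$. Hence
$$\|h\|_{H^3}\le C\big(\|Lh\|_{H^{3-m}}+\|h\|\big),$$
and an element of any $H^s$ killed by $L$ lies in $H^3$.

Since $\|I\Phi\|^2=\langle Lh,h\rangle$, \eqref{lower} gives $\|h\|\le C\|h\|_{H^3}^{2/3}\|Lh\|^{1/3}$. By Young's inequality and density, $\|h\|_{H^3}\le C\|Lh\|_{H^{3-m}}$ on $H^3$. So $L:H^3\to H^{3-m}$ has closed range, and $L$ is injective on every $H^s$. Being symmetric, it is onto.

Finally, conjugation by $e^{\ep\varrho}$ multiplies the kernel of $N$ by $e^{\ep(\varrho(x)-\varrho(x'))}$. This differs from $1$ by a function whose derivatives of each order are $O(\ep(1+d)e^{\ep d})$. The same bounds show that $e^{\ep\varrho}Ne^{-\ep\varrho}-N:H^3\to H^4$ has norm $O(\ep)$, which proves the last assertion.
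\end{proof}

\section{Proof of main theorem}

Let $X,Y$ be Anosov planes, and identify their boundaries by the Moebius map $f$. This identifies their spaces of geodesics with a single set $\GG$.

\subsection{The geodesic conjugacy}

Since $f$ is Moebius, the difference of the Gromov products at the two base points has the form $m(\xi)+m(\eta)$. By \eqref{basepoint}, we can add constants to the Busemann functions $B'_\xi$ of $Y$ so that
\begin{equation}\label{moeb}
B_\xi(x)+B_\eta(x)-2(\xi|\eta)_x=B'_\xi(y)+B'_\eta(y)-2(\xi|\eta)_y
\end{equation}
for all $x\in X$, $y\in Y$ and $\xi\ne\eta$. Let $v\in T^1_xX$ be tangent to the geodesic from $\eta$ to $\xi$. As in \cite{biswas3}, let $\phi(v)$ be the unit tangent vector to the corresponding geodesic of $Y$ at the point $y$ where $B'_\xi(y)=B_\xi(x)$. Then also $B'_\eta(y)=B_\eta(x)$. So $\phi:T^1X\to T^1Y$ is a bijection which commutes with the flows and the flips, and preserves stable and unstable leaves.

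The second half of the next proof is a uniform version of an argument going back to Feldman and Ornstein \cite{fo}.

\begin{lemma}\label{conj}
The map $\phi$ is a $C^1$ diffeomorphism preserving the contact forms, and hence the Liouville measures. For a suitable orientation of $Y$ we have $d\phi\,U^\pm=\beta^\pm U^\pm$, where $\beta^\pm>0$ and $\log\beta^\pm$ are bounded and uniformly continuous.
\end{lemma}

\begin{proof}
Let $\delta$ be a hyperbolicity constant for both surfaces. With $v,x,y,\xi,\eta$ as above, \eqref{moeb} gives for any other boundary point $\zeta$
$$B_\zeta(x)-B'_\zeta(y)\le2\min\{(\zeta|\xi)_x,(\zeta|\eta)_x\}\le2\delta.$$
By symmetry, $|B_\zeta(x)-B'_\zeta(y)|\le2\delta$. Since $d(x_1,x_2)=\sup_\zeta(B_\zeta(x_1)-B_\zeta(x_2))$, the map $\phi$ changes distances between footpoints by at most $4\delta$.

Let $v_1=h^-_sv$. The geodesics of $v$ and $v_1$ stay within distance $1$ on $[-R,R]$, where $R\to\infty$ uniformly as $s\to0$. By (S), $\phi v$ is within $Ce^{-aR}$ of $g_t\phi v_1$ for some $t$. Comparing the values of $B'_\xi$ gives $|t|\le Ce^{-aR}$. So $\phi$ is uniformly continuous along stable leaves, and likewise along unstable leaves and orbits. By Lemma \ref{hopf}, nearby vectors are joined by three uniformly short arcs of these kinds. Hence $\phi$ is uniformly continuous, and so is $\phi^{-1}$.

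Write $\phi(h_s^\pm v)=h^\pm_{\sigma^\pm(v,s)}\phi(v)$. Then $\sigma^\pm\to0$ uniformly as $s\to0$. For fixed small $s\ne0$, the functions $\sigma^\pm(\cdot,s)$ are uniformly continuous and bounded away from $0$.

For small $s,u$, exactly one orbit meets both the stable leaf of $h^+_uv$ and the unstable leaf of $h^-_sv$. The time $D(v,s,u)$ between the two intersection points is preserved by $\phi$. The contact form $\alpha$ vanishes on $U^\pm$. So by Stokes' theorem, $D$ is the $d\alpha$-area of the quadrilateral in $\GG$ bounded by the four leaves involved. In a local transversal the two foliations are tangent to line fields with uniformly bounded derivative, so their holonomies across the quadrilateral have derivative $1+o(1)$. As $|d\alpha(U^+,U^-)|=w$, we get $D=\pm w(v)su\,(1+o(1))$ with a universal sign, uniformly as $(s,u)\to0$. Thus
$$\frac{\sigma^-(v,s)}s\cdot\frac{\sigma^+(v,u)}u=\frac{w_X(v)}{w_Y(\phi v)}\,(1+o(1)).$$
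The variables $s$ and $u$ are independent. Hence $\log|\sigma^\pm(v,s)/s|$ is uniformly Cauchy as $s\to0$. The limits $\beta^\pm=\lim\sigma^\pm/s$ therefore exist and have the same constant sign, and $\log|\beta^\pm|$ are bounded and uniformly continuous. Reversing the orientation of $Y$ changes this sign. So $\phi$ has continuous derivatives along the frame $E,U^+,U^-$, and the lemma follows.
\end{proof}

We fix this orientation. The spaces $L^2(\GG)$ and $C_c^1(\GG)$ are now the same for $X$ and $Y$.

\subsection{The Hilbert transform at infinity}

\begin{lemma}\label{limit}
Let $S\in C_c^1(\GG)$. As $t\to\pm\infty$, the functions $\HH_XS(g_tv)$ and $\HH_YS(g_t\phi v)$ converge, locally uniformly in $v\in T^1X$, to the same limit $S^\pm(v)$.
\end{lemma}

\begin{proof}
Using the flip, we may assume $t\to+\infty$. We first compute the limit in one surface. Let $x_t=\pi g_tv$. The curve $g_{-t}(T^1_{x_t}X)$ consists of the inward normals to the circle of radius $t$ about $x_t$. Parametrize it as the integral curve $v_t(s)$ of $\Ep+r_t^-V$ with $v_t(0)=v$. Then $v_t(s)\to h_s^-v$ in $C^1$ on bounded intervals. Also
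$$g_tv_t(s)=R_{-\theta_t(s)}g_tv,\qquad \theta_t(0)=0,\qquad\theta_t'(s)=1/J(\pi v_t(s),x_t).$$
By \eqref{jacobi}, $d(g_{t'}v_t(s),g_{t'}v)\le C|s|e^{-at'}$ for $0\le t'\le t$, and $\theta'_t(s)$ is asymptotic to $w(t)\exp\int_0^tr^-$, computed along the orbit of $v_t(s)$. Since $r^-$ and $w$ are Lipschitz,
$$\frac{\theta_t'(s)}{\theta_t'(0)}\longrightarrow\kappa_v(s):=\exp\int_0^\infty\big(r^-(g_{t'}h_s^-v)-r^-(g_{t'}v)\big)\,dt'$$
locally uniformly. Put $\vartheta_v(s)=\int_0^s\kappa_v$.

The geodesics in the support of $S$ meet a fixed ball about $\pi v$. On this ball the radial projection from $x_t$ onto the circle is Lipschitz, uniformly for large $t$. So on the fibre over $x_t$, the function $S$ is supported on the vectors $\pm g_tv_t(s)$ with $|s|\le s_0$, where $s_0$ does not depend on $t$. The arc with the minus sign contributes $o(1)$ to $\HH S(g_tv)$, because its length tends to $0$. On the other arc, write $S=(S-S(v))+S(v)$, and use dominated convergence for the first term and direct integration for the second. This gives
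\begin{equation}\label{hinf}
\lim_{t\to\infty}\HH S(g_tv)=\frac1\pi\,\mathrm{p.v.}\!\int S(h_s^-v)\,\frac{d\vartheta_v(s)}{\vartheta_v(s)}.
\end{equation}
All the estimates are locally uniform in $v$.

Differentiating $\phi g_t=g_t\phi$ along $U^-$ gives
$$\beta^-(g_tv)\exp\int_0^tr_X^-(g_{t'}v)\,dt'=\beta^-(v)\exp\int_0^tr_Y^-(g_{t'}\phi v)\,dt'.$$
Divide this identity at $h_s^-v$ by the identity at $v$, and let $t\to\infty$. Since $\log\beta^-$ is uniformly continuous, we get
$$\beta^-(v)\,\kappa_v(s)=\beta^-(h_s^-v)\,\kappa_{\phi v}(\sigma^-(v,s)).$$
As $\partial_s\sigma^-(v,s)=\beta^-(h_s^-v)$, this says that $\vartheta_{\phi v}(\sigma^-(v,s))=\beta^-(v)\vartheta_v(s)$. So the right side of \eqref{hinf} is the same for both surfaces.
\end{proof}

\begin{prop}\label{transfer}
Let $W\in L^2(\GG)$ be even. If $W$ is holomorphic with zero fibre averages on $T^1Y$, then the same is true on $T^1X$.
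\end{prop}

\begin{proof}
Let $S\in C_c^1(\GG)$ be odd. By \eqref{commutator}, $E\HH S=(\Ep S)_0$. So in both surfaces the X-ray transform of $(\Ep S)_0$ is $S^+-S^-$. By Lemma \ref{schur},
$$\int_X(\Ep S)_0\,W_0\,dA=\int_\GG(S^+-S^-)\,W\,d\lambda=\int_Y(\Ep S)_0\,W_0\,dA=0,$$
where each outer integrand is computed in its own surface. Take $S=I\Ep h$ with $h\in C_c^\infty(X)$. Then $W_0\in L^2(X)$ is orthogonal to every $N^\perp h$. By Proposition \ref{invert}, $W_0=0$ on $X$. Now \eqref{commutator} shows that $\HH_XW$ is flow-invariant.

Fix $\chi\in C_c(T^1X)$, and for $S\in L^2(\GG)$ put
$$\Lambda_t(S)=\int_{T^1X}\big(\HH_XS(g_tv)-\HH_YS(g_t\phi v)\big)\chi(v)\,dv.$$
In either surface, the image of a compact set under $g_t$ is covered by a bounded number of sets $A_R$, and $\HH$ is a contraction of $L^2(A_R)$. By \eqref{annuli}, the functionals $\Lambda_t$ are uniformly bounded on $L^2(\GG)$. By Lemma \ref{limit} they tend to $0$ on the dense subspace $C_c^1(\GG)$ as $t\to\infty$, so $\Lambda_t(W)\to0$. But $\HH_YW=-iW$, so $\Lambda_t(W)=\int(\HH_XW+iW)\chi$ for every $t$. Therefore $\HH_XW=-iW$.
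\end{proof}

\subsection{A holomorphic function attached to a point}

In this subsection we work in $Y$. Fix $y\in Y$. By \eqref{poincare} and elliptic regularity, $\Delta:H^4\to H^2$ is an isomorphism, and it remains so with weights $e^{-\ep\varrho}$ for small $\ep$. Correcting a local fundamental solution, we find $\varphi$ with $\Delta\varphi=2\pi\delta_y$ which lies in $e^{-\ep\varrho}H^4$ away from $y$. It tends to $0$ at infinity, so it is a negative, nonconstant subharmonic function. Hence there is a biholomorphism $z$ from $Y$ to the unit disc with $z(y)=0$. By the maximum principle, $\varphi=\log|z|$ for any such $z$.

Let $r=d(y,\cdot)$ and $\omega_y=\Ep(r^2/2)$. This is a smooth real function on $T^1Y$. It vanishes at $v$ exactly when the geodesic of $v$ passes through $y$. At such a vector $d\omega_y\ne0$, since $V\omega_y=\pm r$ there, and $\Ep\omega_y=1$ over $y$.

\begin{prop}\label{point}
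There is a bounded, continuous, even, holomorphic, flow-invariant function $W^y$ on $T^1Y$ with fibre average $z$, such that:

(i) $W^y=\omega_y\Theta$, where $\Theta$ is locally H\"older, has no zeros, and has winding number $1$ along the fibres;

(ii) $\|W^y-z\|_{L^2(A_R)}$ is bounded as $R\to\infty$.
\end{prop}

\begin{proof}
We write $\omega=\omega_y$. We first note that $r^2/|z|^2$ is smooth and positive. Indeed, if the metric is $e^{2l}|dz|^2$, then $q=r^2$ satisfies $q_zq_{\bar z}=e^{2l}q$ and $q=e^{2l(0)}z\bar z+O(|z|^3)$. Suppose $cz^k$, with $k\ge3$, were the lowest nonzero pure power of $z$ in the Taylor series of $q$. Comparing coefficients of $z^k$ would give $kc=c$, which is impossible. As $q$ is real, its Taylor series is divisible by $z\bar z$, and the assertion follows.

\emph{Step 1: the modulus.} The signed distance $n(\gamma)$ from $y$ to a geodesic $\gamma$ is a smooth defining function for the circle of geodesics through $y$, near that circle. Let $P'=\chi(n)\log|n|$, where $\chi$ is an even cutoff function with small support, equal to $1$ near $0$. Since $n$ and $\omega$ define the same hypersurface of $T^1Y$, the function $P'-\log|\omega|$ is smooth. Also $(\log|\omega|)_0=\log(r/2)$. So $\psi=\log|z|-P'_0$ is smooth on $Y$.

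For $x$ far from $y$, put $x_s=\exp_y(sR_{\pi/2}\ora{yx})$. By Lemma \ref{distance}, if the support of $\chi$ is small enough, the geodesics through $x$ in the support of $P'$ cross a segment $\{x_s:|s|\le s_1\}$ at angles $\alpha_s$ close to $\pi/2$. Here $s_1$ is small and independent of $x$. Thus
$$P'_0(x)=\frac1\pi\int_{-s_1}^{s_1}P'(\ora{x_sx})\,\frac{\sin\alpha_s}{J(x,x_s)}\,ds.$$
The function $n(\ora{x_sx})$ has bounded derivatives in $(s,x)$. It vanishes at $s=0$, where its $s$-derivative is $\pm1$. So $P'(\ora{x_sx})-\log|s|$ has bounded derivatives of every order, and each derivative of $P'_0$ is $O(1/J(y,\cdot))$. It follows that $\psi\in e^{-\ep\varrho}H^4$ for small $\ep$.

By Proposition \ref{invert}, $\psi=Nh$ for a real $h\in e^{-\ep\varrho}H^3$. By the Sobolev embedding, $|h|+|\nabla h|\le Ce^{-\ep\varrho}$. Hence $Ih$ is bounded. It is locally H\"older, because for $v,v'$ in a compact set
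$$|h(\pi g_tv)-h(\pi g_tv')|\le C\min\{e^{-\ep|t|},\,e^{C|t|}d(v,v')\}.$$
It lies in $L^2(\GG)$ by Lemma \ref{schur}. So $P=P'+Ih$ is an even real function in $L^2(\GG)$ which is bounded above. Moreover $P_0=\log|z|$, and $p=P-\log|\omega|$ is locally H\"older on $T^1Y$.

\emph{Step 2: the argument.} Over $Y\setminus\{y\}$, define
$$W^y=z\exp(P-P_0+i\HH P)=\exp\big(P+i(\arg z+\HH P)\big).$$
On each fibre this is a bounded outer function with average $z$. It is even, and $|W^y|=e^P$ is bounded. By \eqref{commutator} and the Cauchy--Riemann equations,
$$E\HH P=\Ep\log|z|=-E\arg z.$$
So $W^y$ is locally flow-invariant.

The function $\omega$ has just two Fourier components $\omega_{\pm1}$, both of modulus $r/2$. Hence $\omega/\omega_{-1}=1+\omega_1/\omega_{-1}$ is the outer function with modulus $2|\omega|/r$ and average $1$. Therefore $W^y=\omega\Theta$, where
$$\Theta=\frac z{\omega_{-1}}\exp(p-p_0+i\HH p).$$
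We have $\omega_{-1}(v)=-\frac i2\,q_{\bar z}\,\overline{dz(v)}$. By the first paragraph of the proof, $q_{\bar z}/z$ is smooth and nonzero at $y$. So $z/\omega_{-1}$ extends to a smooth function without zeros on $T^1Y$, with winding number $1$. The function $\HH p$ is locally H\"older, possibly with a smaller exponent than $p$. This proves (i). It also shows that $W^y$ extends continuously over $y$, and the extension is flow-invariant by continuity.

Outside a ball about $y$, the function $P-P_0$ is bounded above. Hence $|W^y-z|\le C|P-P_0+i\HH P|$ there. For large $R$ this gives $\|W^y-z\|_{L^2(A_R)}\le C\|P\|_{L^2(A_R)}$, and (ii) follows from \eqref{annuli}.
\end{proof}

\subsection{Concurrent geodesics}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Fix $x\in X$ and two distinct geodesic lines through $x$. Their endpoints are linked, so the corresponding geodesics of $Y$ meet at a point $y$. We show that every geodesic through $x$ corresponds to a geodesic through $y$.

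Choose $y'\ne y$ on one of these two geodesics of $Y$, call it $\gamma$. Let $z$ be as above, and put $c=z(y')\ne0$ and $z'=(z-c)/(1-\bar cz)$. Let $W=W^y$, and let $W^{y'}$ be the function given by Proposition \ref{point} for $y'$ and $z'$. Define
$$Z=W^{y'}(1-\bar cW)-(W-c).$$
This is a bounded, continuous, even function on $\GG$, and $Z(\gamma)=c$. On $T^1Y$ it is holomorphic, with fibre average $z'(1-\bar cz)-(z-c)=0$. Also $|Z|\le C(|W-z|+|W^{y'}-z'|)$. By Proposition \ref{point}(ii) and \eqref{annuli}, $Z\in L^2(\GG)$.

So Proposition \ref{transfer} applies to $ZW^k$ for every $k\ge0$. By continuity, the restriction of $ZW^k$ to the circle $T^1_xX$ is the boundary value of a function $G_k$ in the disc algebra. We have $G_0\not\equiv0$, since $Z(\gamma)\ne0$. Moreover $G_1^k=G_0^{k-1}G_k$ and $|G_k|\le\|Z\|_\infty\|W\|_\infty^k$. Taking $k$-th roots and letting $k\to\infty$ gives $|G_1|\le\|W\|_\infty|G_0|$. Hence $G_1/G_0$ is a bounded holomorphic function. Its boundary values are $W\circ\phi$, which therefore has no negative Fourier coefficients on $T^1_xX$.

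The fibres generate the fundamental groups of $T^1X$ and $T^1Y$, and $\phi$ is a $C^1$ diffeomorphism. So on $T^1_xX$, with angular coordinate $\theta$, we can write
$$\Theta\circ\phi=e^{im\theta}e^{u_1+iu_2},$$
where $m=\pm1$ and $u_1,u_2$ are real H\"older functions. By Proposition \ref{point}(i),
$$(\omega_y\circ\phi)\,e^{u_1+\HH u_2}=e^{-im\theta}\,(W\circ\phi)\,e^{-i(u_2+i\HH u_2)}.$$
The right side has no Fourier coefficients of index below $-1$, and the left side is real. So this function is a trigonometric polynomial of degree at most one. It vanishes at the four unit vectors tangent to the two chosen geodesics, and hence it vanishes identically. Thus $\omega_y\circ\phi=0$ on $T^1_xX$, as claimed. The point $y$ is determined by $x$, and we put $F(x)=y$.

For $v\in T^1_xX$ we can now write $\phi(v)=g_{t(v)}v'$ with $v'\in T^1_yY$. The function $t=E(r^2/2)\circ\phi$ is $C^1$. The contact forms vanish on the fibres and are preserved by $\phi$ and by the flows, so $dt=0$. Since $\phi$ commutes with the flips, $t(-v)=-t(v)$. Hence $t=0$, that is, $\pi\circ\phi=F\circ\pi$.

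It follows that $F$ is onto, and that it maps each unit speed geodesic to the unit speed geodesic with the corresponding endpoints. All geodesics are minimizing, so $F$ is an isometry extending $f$. It is unique, because each point is the intersection of two geodesics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mls}]
The reduction is that of Otal \cite{otal1}. Let $X,Y$ be the two universal covers, and let $\Gamma=\pi_1(\Sigma)$. The identity map is bi-Lipschitz, so it induces an equivariant homeomorphism $f:\partial X\to\partial Y$. A hyperbolic element $k\in\Gamma$ with repelling and attracting fixed points $k^-,k^+$ has translation length
$$\ell(k)=B_{k^-}(ko)=d(o,ko)-2(k^-|ko)_o.$$
Let $j,k$ be hyperbolic elements with four distinct fixed points. Then $j^nk^n$ is hyperbolic for large $n$, with $j^nk^no\to j^+$ and $(j^nk^n)^-\to k^-$. Since $d(o,j^nk^no)=d(j^{-n}o,k^no)$, we get
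$$\ell(j^nk^n)-\ell(j^n)-\ell(k^n)\longrightarrow2\big((j^-|j^+)_o+(k^-|k^+)_o-(j^-|k^+)_o-(k^-|j^+)_o\big).$$
So the marked length spectrum determines $[j^-,k^-,j^+,k^+]$. The limit set is the whole circle, so the pairs $(k^-,k^+)$ are dense in $\partial X\times\partial X$. By continuity $f$ is Moebius. The isometry $F$ of Theorem \ref{mainthm} is equivariant by uniqueness. It therefore descends to an isometry between the two metrics on $\Sigma$ which is homotopic to the identity.
\end{proof}

\end{document}
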